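\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Two-phase problems and the Bellman equation in 3D]{The sharp H\"older exponent for anisotropic two-phase problems in 3D, and the Bellman equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp substitute in 3D for the Alt--Caffarelli--Friedman estimate when the two phases are governed by different operators. It follows that solutions of anisotropic two-phase free boundary problems are $C^{1/2}$ whatever the ellipticity constants, and we show that $1/2$ is the best such exponent. For the Bellman equation with two operators in 3D we obtain $C^{2,1/2}$ and $W^{3,5}$ regularity.
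\end{abstract}

\maketitle

\section{Introduction}

The simplest equation of stochastic control is the Bellman equation with two controls,
\begin{equation}\label{BE}
\min\{L_1v,L_2v\}=0 \quad \text{in } B_1\subset\R^n,
\end{equation}
where
$$L_iv:=\tr(A_iD^2v),\qquad \lambda I\le A_i\le\Lambda I,$$
and the symmetric matrices $A_1$, $A_2$ are constant.

Brezis and Evans \cite{BE} proved that solutions belong to $W^{3,2}$ and to $C^{2,\alpha}$ for some small $\alpha>0$. The second fact is now part of the Evans--Krylov theorem \cite{E,K}. They also asked whether $v\in C^{2,\alpha}$ for all $\alpha<1$ and $v \in W^{3,p}$ for all $p<\infty$.

The answer depends on the dimension. In 2D, Caffarelli, De Silva and Savin \cite{CDS} showed that $v\in C^{2,1}$. In 4D, Fern\'andez-Real \cite{FR} recently found, for each $\alpha\in(0,1)$, two operators and a nontrivial solution which is homogeneous of degree $2+\alpha$. Thus for $n\ge4$ no positive exponent works for all pairs of operators. The case $n=3$ was left open in \cite{FR}, and to our knowledge no exponent valid for all pairs was known there. We show that the 4D degeneration does not take place in 3D.

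\begin{thm}\label{T1}
Let $n=3$ and let $v$ be a bounded viscosity solution of \eqref{BE}. Then $v\in C^{2,1/2}_{loc}$. More precisely, there are $\alpha>1/2$ and $C$, depending only on $\lambda,\Lambda$, such that
$$\|v\|_{C^{2,\alpha}(B_{1/2})}\le C\|v\|_{L^\infty(B_1)}.$$
\end{thm}

For the third derivatives we have the following.

\begin{thm}\label{T2}
Let $v$ be a viscosity solution of \eqref{BE} with $|v|\le1$. Then
$$\|v\|_{W^{3,p}(B_{1/2})}\le C(n,\lambda,\Lambda),$$
with $p=5$ if $n=3$, and with $p=3$ in any dimension.
\end{thm}

For $n\ge4$ the examples of \cite{FR} rule out every $p>4$.

The functions $L_2v$ and $L_1v$ are the two phases of a free boundary problem \cite{AM,CDS}, and our main results concern problems of this type. We work in the setting of \cite{CDS}. Let $u\in C(B_1)$ be a bounded solution of
\begin{equation}\label{TP}
\left\{
\begin{array}{ll}
L_1u=0 & \text{in } \{u>0\},\\
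L_2u=0 & \text{in } \{u\le0\}^\circ,\\
u_\nu^+=G(u_\nu^-,\nu) & \text{on } F(u):=\p\{u>0\}\cap B_1.
\end{array}
\right.
\end{equation}
The last condition is meant in the viscosity sense, see Section 3. The coefficients $A_i(x)$ are now allowed to be H\"older continuous, with $\lambda I\le A_i(x)\le\Lambda I$. On $G$ we only assume linear growth: for some $\kappa\ge1$,
\begin{equation}\label{G}
\kappa^{-1}b\le G(b,\nu)\le\kappa b\qquad\text{for all } b\ge\kappa,\ |\nu|=1.
\end{equation}
This includes the Bernoulli condition $G=\sqrt{1+b^2}$, and $G=g(\nu)b$ with $g$ positive and continuous.

\begin{thm}\label{T3}
Let $n=3$ and let $u$ be as above. There is $\alpha>1/2$, depending only on $\lambda,\Lambda$, such that
$$\|u\|_{C^{\alpha}(B_{1/2})}\le C\left(1+\|u\|_{L^\infty(B_1)}\right).$$
The constant $C$ depends on $\lambda$, $\Lambda$, $\kappa$ and the H\"older norms of the $A_i$.
\end{thm}

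In 2D the solutions of \eqref{TP} are Lipschitz \cite{CDS}, and it was observed in the same paper that this fails in 3D. Soave and Terracini \cite[Proposition 3.7]{ST} constructed disjointly supported subsolutions of two constant coefficient operators in 3D which are homogeneous of the same degree less than one. We show that the degree can approach $1/2$, with the free boundary condition satisfied.

\begin{thm}\label{T4}
For every $\alpha_0>1/2$ there are constant positive definite matrices $A_1$, $A_2$ and a continuous $g:S^2\to(0,\infty)$ such that \eqref{TP}, with $G(b,\nu)=g(\nu)b$, has a nonzero solution in $\R^3$ which is homogeneous of degree less than $\alpha_0$.
\end{thm}

So the best H\"older exponent valid for the whole class \eqref{TP}--\eqref{G} is exactly $1/2$ in 3D. This lies between the Lipschitz estimate of \cite{CDS} in 2D and the absence of any such exponent for $n\ge4$, which follows from \cite{FR}. The function $g$ in Theorem \ref{T4} is not the one produced by the Bellman equation, and we do not claim that Theorems \ref{T1} and \ref{T2} are optimal. In particular, we do not decide whether solutions of \eqref{BE} in 3D are $C^{2,1}$.

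Theorems \ref{T1} and \ref{T3} come from one estimate, in which no free boundary condition appears.

\begin{thm}\label{T5}
Let $n=3$ and let the $A_i(x)$ be as in \eqref{TP}. Assume that $u_1,u_2\in C(B_1)$ satisfy, in the viscosity sense,
\begin{equation}\label{pair}
0\le u_i\le1,\qquad L_iu_i\ge0,\qquad u_1u_2=0\qquad\text{in } B_1.
\end{equation}
Then
\begin{equation}\label{prod}
u_1(x)\,u_2(y)\le C|x-y|^{1+\delta}\qquad\text{for all } x,y\in B_{1/2}.
\end{equation}
Here $\delta\in(0,1)$ depends only on $\lambda,\Lambda$, and $C$ depends also on the H\"older norms of the $A_i$.
\end{thm}

In particular, if the $A_i$ are constant and $u_1,u_2$ are nonzero and homogeneous of degrees $\alpha_1,\alpha_2$, then
$$\alpha_1+\alpha_2>1,$$
and by Theorem \ref{T4} the constant $1$ is sharp. For $L_1=L_2$ the corresponding statement is the Friedland--Hayman inequality $\alpha_1+\alpha_2\ge2$ \cite{FH}, on which the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF} rests. Operators which differ by a scalar factor are treated in \cite{KLS}. The closest earlier result is the anisotropic monotonicity formula of \cite{ST}. It holds in every dimension, with an exponent in $(0,2)$ which depends on the matrices and is defined through an optimal partition problem.

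To prove Theorem \ref{T5} we study the maximum of $u_1(x)u_2(y)/N(x-y)^{1+\delta}$ for a suitable norm $N$. Doubling the variables in this way goes back to Ishii and Lions \cite{IL}, and it corresponds to the coupling of diffusions by reflection \cite{LR}. The difficulty is that the two operators are far apart, and the main point is the choice of $N$. The dimension enters through a single algebraic fact: in 3D, after multiplying $A_1$ by a constant, $A_1-A_2$ has at most one positive and one negative eigenvalue.

Section 2 contains the proof of Theorem \ref{T5} for constant coefficients. In Section 3 we pass to variable coefficients and prove Theorem \ref{T3}. The examples of Theorem \ref{T4} are given in Section 4. In Section 5 we return to the Bellman equation and prove Theorems \ref{T1} and \ref{T2}.

\section{The product estimate}

In this section the $A_i$ are constant, and $c$, $C$ denote positive constants depending only on $\lambda,\Lambda$. We write $A(\xi):=A\xi\cdot\xi$. For later use we allow semicontinuous functions. Recall that an upper semicontinuous viscosity subsolution of $L_i$ is a subharmonic function after a linear change of variables.

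\begin{prop}\label{P1}
Theorem \ref{T5} holds when the $A_i$ are constant and the $u_i$ are upper semicontinuous.
\end{prop}

We first normalize the matrices. After a linear change of variables, $A_2=I$ and $A_1=\mathrm{diag}(\theta_1,\theta_2,\theta_3)$ with $\theta_1\ge\theta_3\ge\theta_2$. Dividing $A_1$ by $\theta_3$ and dilating $x_2$ we reach
$$A_1=\mathrm{diag}(\theta_1/\theta_3,1,1),\qquad A_2=\mathrm{diag}(1,\theta_3/\theta_2,1).$$
Each of these is the identity plus a nonnegative matrix of rank at most one. Hence there are vectors $p,q$, with $|p|,|q|\le C$, such that
\begin{equation}\label{pq}
A_1=I+(p+q)\otimes(p+q),\qquad A_2=I+(p-q)\otimes(p-q).
\end{equation}
The change of variables and its inverse have norm at most $C$, and \eqref{prod} is trivial for $|x-y|\ge c$. It is therefore enough to prove Proposition \ref{P1} for the matrices \eqref{pq}.

\begin{defn}
For $d\in\R^3$ let
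$$N(d):=\min\left\{\sqrt{|z|^2+a^2}+\sqrt{|z|^2+b^2}\ :\ d=z+ap+bq,\ \ z\in\R^3,\ a,b\in\R\right\}.$$
\end{defn}

This is the quotient of a norm on $\R^5$. So $N$ is a norm, and $c|d|\le N(d)\le2|d|$. It need not be differentiable. Its subdifferential $\p N(d)$ consists of the vectors $\xi$ such that $\xi\cdot d'\le N(d')$ for all $d'$, with equality at $d'=d$. Such vectors satisfy $|\xi|\le2$.

The next lemma gives the directions in which the points $x$ and $y$ will be moved.

\begin{lem}[Coupling]\label{L1}
There is $\delta_0>0$, depending only on $\lambda,\Lambda$, with the following property. If $N(d)=1$ and $\xi\in\p N(d)$, then there are vectors $X_j,Y_j$ and numbers $K_j$, $0\le j\le3$, such that
\begin{equation}\label{c1}
\sum_jX_j\otimes X_j=A_1,\qquad\sum_jY_j\otimes Y_j=A_2,
\end{equation}
\begin{equation}\label{c2}
N\big(d+t(X_j-Y_j)\big)\le1+t\,\xi\cdot(X_j-Y_j)+\frac{t^2}2K_j+o(t^2)\qquad\text{as } t\to0,
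\end{equation}
\begin{equation}\label{c3}
\sum_j\big[K_j+2(\xi\cdot X_j)(\xi\cdot Y_j)\big]\le-\delta_0.
\end{equation}
\end{lem}

\begin{proof}
We call a triple $(X,Y,K)$ \emph{admissible} if it satisfies \eqref{c2}, and we call $K+2(\xi\cdot X)(\xi\cdot Y)$ its \emph{cost}.

\medskip

{\bf Step 1.} We describe $\xi$. Let $(z,a,b)$ realize the minimum in $N(d)$, and set
$$r_1:=\sqrt{|z|^2+a^2},\qquad r_2:=\sqrt{|z|^2+b^2},\qquad r_1+r_2=1.$$
Exchanging $p$ and $q$ does not change $N$, $A_1$ or $A_2$, so we may assume $r_1\ge r_2$. Since $\xi\in\p N(d)$, the function
$$(z',a',b')\mapsto\sqrt{|z'|^2+a'^2}+\sqrt{|z'|^2+b'^2}-\xi\cdot(z'+a'p+b'q)$$
is nonnegative and vanishes at $(z,a,b)$. Put
$$m:=|\xi|,\qquad c_1:=\frac{|z|}{r_1},\qquad c_2:=m-c_1,\qquad s_1:=\xi\cdot p,\qquad s_2:=\xi\cdot q.$$
Differentiating in $a'$ we find $s_1=a/r_1$, so $c_1^2+s_1^2=1$.

If $r_2>0$, then differentiating in $z'$ and $b'$ gives $\xi=z/r_1+z/r_2$ and $s_2=b/r_2$. Hence
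\begin{equation}\label{smooth}
c_2=\frac{|z|}{r_2},\qquad c_2^2+s_2^2=1,\qquad\frac{c_1}{r_2}=\frac{c_1(r_1+r_2)}{r_2}=m.
\end{equation}

If $r_2=0$, then $z=0$, $b=0$, $c_1=0$ and $c_2=|\xi|$. The first square root has zero gradient in $(z',b')$ at this point, so minimality gives $c_2^2+s_2^2\le1$.

In both cases
\begin{equation}\label{cs}
0\le c_1\le c_2\le1,\qquad c_2^2+s_2^2\le1,\qquad c_1(c_2^2+s_2^2)=c_1.
\end{equation}
Moreover $1=c_1^2+s_1^2\le m^2(1+|p|^2)$, so $m\ge c$. We let $e:=\xi/m$, and note that $z=|z|e$.

\medskip

{\bf Step 2.} We construct two admissible triples whose total cost is at most zero. Let
\begin{align*}
X_0&:=c_1e+s_1(p+q),& Y_0&:=-c_1e-s_1(p-q),& K_0&:=4c_1ms_2^2,\\
X_*&:=-s_1e+c_1(p+q),& Y_*&:=-s_1e+c_1(p-q),& K_*&:=4c_1mc_2^2.
\end{align*}
If $\Pi$ is the orthogonal projection on $e^\perp$, then
\begin{equation}\label{cov}
X_0\otimes X_0+X_*\otimes X_*+\Pi=A_1,\qquad Y_0\otimes Y_0+Y_*\otimes Y_*+\Pi=A_2.
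\end{equation}
We also have
\begin{align*}
\xi\cdot X_0&=1+c_1c_2+s_1s_2,& \xi\cdot Y_0&=-1-c_1c_2+s_1s_2,\\
\xi\cdot X_*&=-s_1c_2+c_1s_2,& \xi\cdot Y_*&=-s_1c_2-c_1s_2.
\end{align*}
Since $X_0-Y_0=2c_1e+2s_1p$ and $X_*-Y_*=2c_1q$, the definition of $N$ gives, for small $|t|$,
\begin{align*}
N\big(d+t(X_0-Y_0)\big)&\le r_1+2t+\sqrt{(|z|+2tc_1)^2+b^2},\\
N\big(d+t(X_*-Y_*)\big)&\le r_1+\sqrt{|z|^2+(b+2tc_1)^2}.
\end{align*}
If $r_2=0$, then $c_1=0$ and both square roots vanish. If $r_2>0$, then up to $o(t^2)$ they equal
$$r_2+2tc_1c_2+\frac{t^2}2\,\frac{4c_1^2s_2^2}{r_2}\qquad\text{and}\qquad r_2+2tc_1s_2+\frac{t^2}2\,\frac{4c_1^2c_2^2}{r_2}.$$
In view of \eqref{smooth}, both triples are admissible in either case.

Denote their costs by $T_0$ and $T_*$. By \eqref{cs} we have $K_0+K_*=4c_1m$ and
\begin{align*}
(\xi\cdot X_0)(\xi\cdot Y_0)&\le(1-c_1^2)(1-c_2^2)-(1+c_1c_2)^2=-m^2,\\
(\xi\cdot X_*)(\xi\cdot Y_*)&=s_1^2c_2^2-c_1^2s_2^2=c_2^2-c_1^2=m(c_2-c_1)\ge0.
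\end{align*}
Therefore
\begin{equation}\label{zero}
T_0+T_*\le4c_1m-2m^2+2m(c_2-c_1)=0.
\end{equation}
Using $c_2-c_1\ge c_2^2(c_2-c_1)$ and $c_2\ge m/2$ we also get
\begin{equation}\label{Tstar}
T_*=2m\,(2c_1c_2^2+c_2-c_1)\ge2m^2c_2^2\ge m^4/2\ge c.
\end{equation}

\medskip

{\bf Step 3.} We use the directions in $e^\perp$ to make the cost negative. Let $(\beta_j,E_j)$, $j=1,2,3$, be an orthonormal basis of $\R\times e^\perp$. Then
$$\sum\beta_j^2=1,\qquad\sum\beta_jE_j=0,\qquad\sum E_j\otimes E_j=\Pi.$$
For $j=1,2,3$ set
$$X_j:=\beta_jX_*+E_j,\qquad Y_j:=\beta_jY_*+E_j,\qquad K_j:=\beta_j^2K_*.$$
Now \eqref{c1} follows from \eqref{cov}. Since $X_j-Y_j=\beta_j(X_*-Y_*)$ and $\xi\cdot E_j=0$, these triples are admissible and have cost $\beta_j^2T_*$.

Let $S:=X_*+Y_*$ and $E:=\frac12[(\xi\cdot S)d-S]$. Then $|E|\le C$, and $E\in e^\perp$ because $\xi\cdot d=1$. We choose the basis so that $(\beta_1,E_1)$ is a positive multiple of $(1,E)$. Then
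$$\beta_1\ge c,\qquad X_1+Y_1=\beta_1(\xi\cdot S)\,d.$$
Finally, we replace $(X_1,Y_1,K_1)$ by $(X_1,-Y_1,0)$. This does not affect \eqref{c1}. The new triple is admissible because $N$ is linear on the ray through $d$, and its cost is $-2\beta_1^2(\xi\cdot X_*)(\xi\cdot Y_*)\le0$. By \eqref{zero} and \eqref{Tstar} the total cost is at most
$$T_0+(1-\beta_1^2)T_*\le-\beta_1^2T_*\le-c.$$
This is \eqref{c3}.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{P1}$]
We may assume that the $u_i$ are smooth in a neighborhood of $\overline B_{3/4}$, and that $u_1(x)u_2(y)=0$ when $x,y\in\overline B_{3/4}$ are close enough. Indeed, the subsolutions $(u_i-\eps)^+$ are supported in the disjoint, relatively closed sets $\{u_i\ge\eps\}$. We convolve each of them with a mollifier of small support which is radial in the coordinates where $L_i$ is the Laplacian. This gives smooth subsolutions with separated supports which lie between $(u_i-\eps)^+$ and $1$. The estimate for these implies \eqref{prod} as $\eps\to0$.

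Let $s:=1+\delta$, with $\delta\in(0,1)$ to be chosen, and let $\rho(x):=\frac9{16}-|x|^2$. The function
$$\Psi(x,y):=\frac{\big(u_1(x)u_2(y)\big)^{1/s}\rho(x)\rho(y)}{N(x-y)},$$
extended by $0$ on the diagonal, is continuous on $\overline B_{3/4}\times\overline B_{3/4}$. We need to show that $\Psi\le C$. Assume that $\Psi$ has a positive maximum at $(x_0,y_0)$. This is an interior point, and
$$r:=N(x_0-y_0)>0.$$
Set $d:=(x_0-y_0)/r$ and $\tau:=r/\min\{\rho(x_0),\rho(y_0)\}$. Since $\Psi(x_0,y_0)\le1/\tau$, it suffices to prove $\tau\ge c$.

Let $f_i:=\frac1s\log u_i+\log\rho$. For small $h,k\in\R^3$, maximality gives
\begin{equation}\label{max}
f_1(x_0+rh)-f_1(x_0)+f_2(y_0+rk)-f_2(y_0)\le\log N(d+h-k).
\end{equation}
Taking $h=k$ we find
$$\xi:=r\nabla f_1(x_0)=-r\nabla f_2(y_0).$$
Taking $k=0$ we find $N(d+h)\ge1+\xi\cdot h+o(|h|)$, hence $\xi\in\p N(d)$ by convexity.

Next we take $h=tX_j$, $k=tY_j$ in \eqref{max}, with the vectors of Lemma \ref{L1}, and we use \eqref{c2}. The terms of order $t$ agree, and those of order $t^2$ give
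$$r^2\left[D^2f_1(x_0)X_j\cdot X_j+D^2f_2(y_0)Y_j\cdot Y_j\right]\le K_j-(\xi\cdot X_j-\xi\cdot Y_j)^2.$$
We sum over $j$. By \eqref{c1} and \eqref{c3},
\begin{equation}\label{upper}
r^2\left[L_1f_1(x_0)+L_2f_2(y_0)\right]\le-\delta_0-A_1(\xi)-A_2(\xi).
\end{equation}

On the other hand, $L_iu_i\ge0$ implies $L_i\log u_i\ge-A_i(\nabla\log u_i)$, so
$$L_if_i\ge-s\,A_i\left(\nabla f_i-\frac{\nabla\rho}\rho\right)-\frac C{\rho^2}.$$
Since $|\xi|\le2$, we obtain
$$r^2\left[L_1f_1(x_0)+L_2f_2(y_0)\right]\ge-(1+\delta)\big(A_1(\xi)+A_2(\xi)\big)-C(\tau+\tau^2).$$
Together with \eqref{upper} this gives $\delta_0\le C\delta+C(\tau+\tau^2)$, with $C$ independent of $\delta$. We choose $\delta$ so that $C\delta\le\delta_0/2$, and conclude that $\tau\ge c$.
\end{proof}

\begin{rem}\label{R1}
The dimension was used only to obtain \eqref{pq}. Proposition \ref{P1} holds in $\R^n$, with the same proof and $0\le j\le n$, whenever $A_1-\theta A_2$ has at most one positive and one negative eigenvalue for some $\theta>0$.
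\end{rem}

\section{Compactness arguments and the two-phase problem}

From now until the end of this section the $A_i(x)$ are H\"older continuous. We use the weak Harnack inequality in the following form (see \cite[Theorem 4.8]{CC}). If $w\ge0$ is a continuous viscosity subsolution of $L_i$ in $B_r$ which vanishes on at least half of the measure of $B_{r/2}$, then
\begin{equation}\label{WH}
\sup_{B_{r/2}}w\le(1-c)\sup_{B_r}w,\qquad c=c(\lambda,\Lambda)>0.
\end{equation}

\begin{lem}\label{L2}
Let $\delta$ be the exponent of Proposition \ref{P1}. There are $\theta,\eps_0\in(0,\frac14)$, depending only on $\lambda,\Lambda$, such that if $u_1,u_2\in C(B_1)$ satisfy \eqref{pair} and $|A_i(x)-A_i(0)|\le\eps_0$ in $B_1$, then
$$\sup_{B_\theta}u_1\,\sup_{B_\theta}u_2\le\theta^{1+\delta/2}.$$
\end{lem}

\begin{proof}
In any ball, one of the two functions vanishes on at least half of the measure. By \eqref{WH}, the product of their suprema decreases by the factor $1-c$ when the radius is halved. Hence, for some small $\beta=\beta(\lambda,\Lambda)>0$,
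\begin{equation}\label{rough}
u_1(x)u_2(y)\le C|x-y|^\beta\qquad\text{for } x,y\in\overline B_{3/4}.
\end{equation}

Fix $\theta\in(0,\frac14)$, and suppose that the conclusion fails for a sequence $u_i^k$ whose coefficients converge uniformly to constant matrices $\bar A_i$. Along a subsequence, the compact sets
$$\{(x,t):\ x\in\overline B_{3/4},\ 0\le t\le u_i^k(x)\}$$
converge in the Hausdorff distance. The limits have the same form, with upper semicontinuous functions $0\le\bar u_i\le1$ in place of $u_i^k$. This means that $\limsup u_i^k(x_k)\le\bar u_i(x)$ for every sequence $x_k\to x$, and that $u_i^k(x_k)\to\bar u_i(x)$ for some sequence $x_k\to x$.

By the stability of viscosity subsolutions under upper limits \cite[Section 6]{CIL}, we have $\tr(\bar A_iD^2\bar u_i)\ge0$ in $B_{3/4}$. By \eqref{rough}, $\bar u_1\bar u_2=0$. Proposition \ref{P1} now gives
$$\theta^{1+\delta/2}\le\sup_{\overline B_\theta}\bar u_1\,\sup_{\overline B_\theta}\bar u_2\le C\theta^{1+\delta},$$
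which is false if $\theta$ was chosen small, depending on $\lambda,\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T5}$]
Fix $x\in B_{1/2}$ and let $M(r):=\sup_{B_r(x)}u_1\,\sup_{B_r(x)}u_2$. There is $r_0>0$ such that the $A_i$ oscillate by at most $\eps_0$ in $B_{r_0}(x)\subset B_1$. For $r\le r_0$ we rescale $B_r(x)$ to $B_1$ and divide each $u_i$ by its supremum. Lemma \ref{L2} gives $M(\theta r)\le\theta^{1+\delta/2}M(r)$. By iteration $M(r)\le Cr^{1+\delta/2}$ for $r \le r_0$, which is \eqref{prod} with $\delta/2$ in place of $\delta$.
\end{proof}

By scaling, \eqref{prod} holds on any compact subset of $B_1$, with a different constant.

We turn to problem \eqref{TP}. The equations in the two phases hold classically, and the free boundary condition is understood as in \cite{CDS}.

\begin{defn}\label{D1}
The function $u$ satisfies $u_\nu^+=G(u_\nu^-,\nu)$ at $y_0\in F(u)$ if the following holds for all $a,b>0$ and all $\psi\in C^2$ such that $\psi(y_0)=0$ and $\nu:=\nabla\psi(y_0)$ is a unit vector:

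1) if $a\psi^+-b\psi^-\le u$ near $y_0$, then $a\le G(b,\nu)$;

2) if $a\psi^+-b\psi^-\ge u$ near $y_0$, then $a\ge G(b,\nu)$.
\end{defn}

The function $u^+$ is continuous, nonnegative, and solves $L_1u^+=0$ where it is positive. So it is a subsolution of $L_1$ in $B_1$. Likewise $u^-$ is a subsolution of $L_2$. A standard barrier argument shows that each of them controls the other.

\begin{lem}[Balance of the phases]\label{L3}
Let $u$ solve \eqref{TP}, with $G$ as in \eqref{G}. Assume that $\pm u(x_0)>0$, $r=\dist(x_0,\{u=0\})$ and $\overline B_{2r}(x_0)\subset B_1$. Then
$$|u(x_0)|\le C\Big(r+\sup_{B_{2r}(x_0)}u^\mp\Big),\qquad C=C(\lambda,\Lambda,\kappa).$$
\end{lem}

\begin{proof}
The rescaling $u(x_0+rx)/r$ preserves the free boundary condition, so we may take $x_0=0$ and $r=1$. Let $y_0\in\p B_1$ with $u(y_0)=0$, and let
$$\psi:=\frac{|x|^{-k}-1}k,$$
with $k=k(\lambda,\Lambda)$ so large that $L_1\psi$ and $L_2\psi$ are positive away from $0$. Note that $|\nabla\psi(y_0)|=1$.

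{\it Case 1:} $u(0)>0$. Then $y_0\in F(u)$. The Harnack inequality and the maximum principle give $u\ge a\psi$ in $B_1\setminus B_{1/2}$, with $a=c\,u(0)$. Since $u^-=0$ on $\p B_1$, the maximum principle also gives $u^-\le-b\psi$ in $B_2\setminus B_1$, with $b=\kappa+C\sup_{B_2}u^-$. Thus $a\psi^+-b\psi^-\le u$ near $y_0$, and $a\le G(b,\nu)\le\kappa b$.

{\it Case 2:} $u(0)<0$. Again $y_0\in F(u)$. Otherwise $u\le0$ and $L_2u=0$ near $y_0$, which contradicts the strong maximum principle. The same two comparisons give $u\le a(-\psi)^+-b(-\psi)^-$ near $y_0$, now with $b=c|u(0)|$ and $a=1+C\sup_{B_2}u^+$. Hence $a\ge G(b,\nu)$, and by \eqref{G} either $b\le\kappa$ or $b\le\kappa a$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T3}$]
Let $\alpha:=(1+\delta)/2$, with $\delta$ as in Theorem \ref{T5}, and $M:=1+\|u\|_{L^\infty(B_1)}$. For $x\in B_{3/4}$ set $r(x):=\min\{\dist(x,\{u=0\}),\frac1{32}\}$. If $0<r(x)<\frac1{32}$, we multiply the inequality of Lemma \ref{L3} by $|u(x)|$ and apply Theorem \ref{T5} to $u^+/M$, $u^-/M$. We get
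$$|u(x)|^2\le Cr(x)|u(x)|+CM^2r(x)^{2\alpha}.$$
Hence $|u(x)|\le CMr(x)^\alpha$, and this is clear also for $r(x)=0$ and $r(x)=\frac1{32}$. When $r(x)>0$, the Harnack inequality and the interior Schauder estimate give
$$|\nabla u(x)|\le C\frac{|u(x)|}{r(x)}\le CMr(x)^{\alpha-1}.$$
Let $x,y\in B_{1/2}$. If $|x-y|\le r(x)/2$ we use the gradient bound along the segment $[x,y]$. Otherwise $r(x),r(y)\le3|x-y|$ and we use the bound on $|u|$. In both cases $|u(x)-u(y)|\le CM|x-y|^\alpha$.
\end{proof}

\section{Homogeneous solutions}

We split $\R^3$ into two cones which interlock like the two pieces of a tennis ball. In the geometry of its own operator, each cone is close to the complement of a half-plane.

\begin{proof}[Proof of Theorem $\ref{T4}$]
We may assume $\alpha_0<1$. For $M,\eps>0$ let
$$\varphi(x_1,x_2):=M\frac{x_2^2-x_1^2}{\sqrt{x_1^2+x_2^2}},\qquad \varphi(0):=0, \qquad\Omega:=\{x_3>\varphi(x_1,x_2)\},$$
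and
$$L_1:=\p_{11}+\eps^2\p_{22}+\p_{33},\qquad L_2:=\eps^2\p_{11}+\p_{22}+\p_{33}.$$
The boundary of the cone $\Omega$ is smooth away from $0$. The map $R(x):=(x_2,x_1,-x_3)$ exchanges $\Omega$ with $\R^3\setminus\overline\Omega$, and $L_1$ with $L_2$.

The first Dirichlet eigenfunction of the spherical section of
$$\Omega_\eps:=\{x_3>\varphi(x_1,\eps x_2)\}$$
extends to a positive harmonic function $W$ in $\Omega_\eps$, homogeneous of some degree $\alpha>0$. We set $W=0$ outside $\Omega_\eps$, and define
$$w(x):=W(x_1,x_2/\eps,x_3),\qquad u:=w-w\circ R.$$
Then $u$ is continuous and homogeneous of degree $\alpha$. It is positive with $L_1u=0$ in $\Omega$, and negative with $L_2u=0$ in $\R^3\setminus\overline\Omega$.

As $\eps\to0$, $\varphi(x_1,\eps x_2)\to-M|x_1|$ locally uniformly. So any compact subset of the wedge $\{x_3>-M|x_1|\}$ lies in $\Omega_\eps$ for small $\eps$. This wedge has opening $\pi+2\arctan M$, and the variational characterization of the first eigenvalue gives
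$$\limsup_{\eps\to0}\alpha\le\frac\pi{\pi+2\arctan M}.$$
We fix $M$ large and then $\eps$ small, so that $\alpha<\alpha_0$.

It remains to find $g$. By boundary regularity and the Hopf lemma, the ratio $u_\nu^+/u_\nu^-$ is positive and continuous on $\p\Omega\setminus\{0\}$, and it is constant on rays. In the rotated coordinates $y_1=(x_2+x_1)/\sqrt2$, $y_2=(x_2-x_1)/\sqrt2$ we have
$$\varphi=2M\frac{y_1y_2}{|y|},\qquad\nabla_y\varphi=2M\left(\frac{y_2^3}{|y|^3},\frac{y_1^3}{|y|^3}\right).$$
Thus $\nabla\varphi$ determines $y/|y|$. It follows that the inner normal $\nu$ is a homeomorphism of the curve $\p\Omega\cap S^2$ onto a compact subset of $S^2$. On this set we define $g(\nu):=u_\nu^+/u_\nu^-$, and we extend $g$ to a positive continuous function on $S^2$.

The condition $u_\nu^+=g(\nu)u_\nu^-$ now holds classically on $\p\Omega\setminus\{0\}$, hence also in the sense of Definition \ref{D1}. At the origin there is nothing to check. Since $u$ takes both signs and $\alpha<1$, no Lipschitz function touches $u$ there from above or from below.
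\end{proof}

\section{The Bellman equation}

In this section the coefficients are constant. The Evans--Krylov theorem (see \cite[Chapter 6]{CC}) states that if $F$ is concave and uniformly elliptic with $F(0)=0$, then viscosity solutions of $F(D^2v)=0$ satisfy interior $C^{2,\beta}$ estimates in terms of $\|v\|_{L^\infty}$. The exponent $\beta>0$ and the constants depend only on $n$ and the ellipticity constants. We also use the interior Schauder and $W^{2,p}$ estimates for linear equations \cite{GT}.

For the Bellman equation the balance of the phases is an identity between measures. The argument works for any number of phases.

\begin{prop}\label{P2}
Let $L_1,\dots,L_k$ have constant coefficients between $\lambda I$ and $\Lambda I$. Let $w_1,\dots,w_k$ be continuous in $B_1\subset\R^3$, with $0\le w_i\le1$ and $w_iw_j=0$ for $i\ne j$. Assume that, as distributions,
\begin{equation}\label{flux}
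0\le L_iw_i\le\kappa\sum_{j\ne i}L_jw_j\qquad\text{for each } i.
\end{equation}
Then $\|w_i\|_{C^\alpha(B_{1/2})}\le C(\lambda,\Lambda,k,\kappa)$, where $\alpha=(1+\delta)/2$ and $\delta$ is the exponent of Proposition \ref{P1}.
\end{prop}

\begin{proof}
Let $\mu_i:=L_iw_i$, and let $x\in\overline B_{3/4}$, $r\le\frac1{32}$. Testing with a cutoff function gives $\mu_i(B_r(x))\le Cr\sup_{B_{2r}(x)}w_i$. By \eqref{flux} and Proposition \ref{P1},
$$\mu_i(B_r(x))^2\le\kappa\sum_{j\ne i}\mu_i(B_r(x))\,\mu_j(B_r(x))\le Cr^2\,r^{1+\delta}.$$
So the restriction $\mu$ of $\mu_i$ to $B_{3/4}$ gives mass at most $Cr^{1+\alpha}$ to every ball of radius $r$.

Let $U$ be the convolution of $\mu$ with the fundamental solution of $L_i$. Then $|U|\le C$. For $h=|x-y|$, summing over dyadic annuli and using $0<\alpha<1$, we have
\begin{align*}
|U(x)-U(y)|&\le C\int_{B_{2h}(x)}\left(\frac1{|x-z|}+\frac1{|y-z|}\right)d\mu(z)+Ch\int_{\R^3\setminus B_{2h}(x)}\frac{d\mu(z)}{|x-z|^2}\\
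&\le Ch^\alpha.
\end{align*}
Since $w_i-U$ is bounded and $L_i(w_i-U)=0$ in $B_{3/4}$, the conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T1}$]
Assume $|v|\le1$. By the Evans--Krylov theorem, the functions
$$w_1:=L_2v,\qquad w_2:=L_1v$$
are continuous and bounded by $C$ in $B_{7/8}$. Equation \eqref{BE} says that $w_i\ge0$ and $w_1w_2=0$. In the open set $\{w_1>0\}$ we have $L_1v=0$, hence $L_1w_1=0$. Thus $w_1$ is a subsolution of $L_1$, and
$$L_2w_2=L_2L_1v=L_1w_1\ge0$$
as distributions. By Proposition \ref{P2} and a covering argument, $\|w_2\|_{C^\alpha(B_{3/4})}\le C$. The Schauder estimate for $L_1v=w_2$ completes the proof.
\end{proof}

\begin{rem}
Positive solutions of the competition system
$$L_iw_i=\beta w_i\sum_{j\ne i}b_{ij}w_j,\qquad b_{ij}>0,$$
satisfy \eqref{flux} with $\kappa=\max b_{ij}/b_{ji}$, and \eqref{flux} passes to uniform limits. So in 3D the segregated limits as $\beta\to\infty$ obtained in \cite{ST} are locally $C^{1/2}$, for any number of species and any diffusion matrices.
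\end{rem}

Our last estimate holds in every dimension. It rests on an integral bound for the curvature of the level sets of $L_2v-L_1v$, in the spirit of the inequality of Sternberg and Zumbrun \cite{SZ}.

\begin{prop}\label{P3}
Let $v$ solve \eqref{BE} in $B_1\subset\R^n$, with $\|v\|_{C^{2,\alpha}(B_1)}\le1$ for some $\alpha\in(0,1)$. Then
$$\|v\|_{W^{3,p}(B_{1/2})}\le C(n,\lambda,\Lambda,\alpha),\qquad p=\frac{3-\alpha}{1-\alpha}.$$
\end{prop}

\begin{proof}
Let $A_0:=(A_1+A_2)/2$ and $H:=(A_2-A_1)/2$. Equation \eqref{BE} reads
\begin{equation}\label{abs}
\tr(A_0D^2v)=|\bar u|,\qquad\bar u:=\tr(HD^2v).
\end{equation}
Let $h_\eps(t):=\sqrt{t^2+\eps^2}-\eps$, and let $v^\eps$ solve
$$\tr(A_0D^2v^\eps)=h_\eps\big(\tr(HD^2v^\eps)\big)\quad\text{in } B_1,\qquad v^\eps=v\quad\text{on }\p B_1.$$
This equation is smooth and concave, with ellipticity constants $\lambda,\Lambda$. So $v^\eps$ is smooth in $B_1$. By comparison $|v^\eps-v|\le C\eps$, and by the Evans--Krylov theorem $u^\eps:=\tr(HD^2v^\eps)$ converges locally uniformly to $\bar u$.

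In Steps 1 and 2 we write $u=u^\eps$, and the constants do not depend on $\eps$. The matrix $A=(a^{ij}):=A_0-h_\eps'(u)H$ is a convex combination of $A_1$ and $A_2$. Differentiating the equation twice gives $\tr(A_0D^2u)=\tr(HD^2(h_\eps(u)))$. This identity and its derivative in $x_k$ can be written as
\begin{equation}\label{lin}
\dv(A\nabla u)=0,\qquad\p_{ij}(a^{ij}u_k)=0.
\end{equation}
By the first equation and the Caccioppoli inequality,
\begin{equation}\label{cac}
\int_{B_r(x)}|\nabla u|\le Cr^{n-1}\osc_{B_{2r}(x)}u\qquad\text{if }\overline B_{2r}(x)\subset B_1.
\end{equation}

\medskip

{\bf Step 1.} Let $\nu:=\nabla u/|\nabla u|$ where $\nabla u\ne0$. We claim that
\begin{equation}\label{curv}
\int_{B_{3/4}\cap\{\nabla u\ne0\}}|\nabla u|\,|\nabla\nu|^2\le C.
\end{equation}
Let $\Phi(\xi):=\sqrt{|\xi|^2+\sigma^2}$. The second equation in \eqref{lin} implies
$$\p_{ij}\big(a^{ij}\Phi(\nabla u)\big)=a^{ij}\Phi_{kl}u_{ki}u_{lj}+(\Phi-\Phi_ku_k)\,\p_{ij}a^{ij},$$
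with $\Phi$ and its derivatives evaluated at $\nabla u$. We let $\sigma\to0$ with $\eps$ fixed. The last term tends to $0$ locally uniformly, since $0\le\Phi-\Phi_ku_k\le\sigma$. The first term on the right is nonnegative, and where $\nabla u\ne0$ it tends to $|\nabla u|\,a^{ij}\p_i\nu\cdot\p_j\nu$. We integrate against a cutoff function and move both derivatives on the left onto it. Then \eqref{curv} follows from Fatou's lemma and \eqref{cac}.

\medskip

{\bf Step 2.} Consider the flux $J:=|\nabla u|\,A\nu\cdot\nu$, extended by $0$ where $\nabla u=0$. It is continuous and comparable to $|\nabla u|$. We claim that
\begin{equation}\label{J}
|\nabla J|\le C|\nabla u|\,|\nabla\nu|\qquad\text{where }\nabla u\ne0.
\end{equation}
Fix such a point, and let $\tau$ range over an orthonormal basis of $\nu^\perp$ there. Since $A$ is a function of $u$, we have $\p_\tau A=0$. Also
$$\p_\tau|\nabla u|=D^2u\,\nu\cdot\tau=|\nabla u|\,\tau\cdot\p_\nu\nu.$$
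So the derivatives in the direction $\tau$ of $J$ and of $V:=|\nabla u|A\nu$ are bounded by the right side of \eqref{J}. For the normal derivative we use $J=V\cdot\nu$ and $\dv V=0$:
$$\p_\nu J=V\cdot\p_\nu\nu+\nu\cdot\p_\nu V=V\cdot\p_\nu\nu-\sum_\tau\tau\cdot\p_\tau V.$$
This proves \eqref{J}.

Let $f_\eps:=\sqrt J$. By \eqref{cac}, \eqref{curv} and \eqref{J}, the Lipschitz functions $(f_\eps-\sigma)^+$, $\sigma>0$, are bounded in $H^1(B_{3/4})$ independently of $\sigma$ and $\eps$. Hence $\|f_\eps\|_{H^1(B_{3/4})}\le C$.

\medskip

{\bf Step 3.} Along a subsequence, $f_\eps\to f$ in $L^2(B_{3/4})$, with $\|f\|_{H^1(B_{3/4})}\le C$. We pass to the limit in $|\nabla u^\eps|\le Cf_\eps^2$ and in \eqref{cac}, and we use that $\bar u\in C^\alpha$. This shows that $\bar u\in W^{1,1}(B_{3/4})$ and
$$|\nabla\bar u|\le Cf^2,\qquad\frac1{|B_r|}\int_{B_r(x)}f^2\le Cr^{\alpha-1}\qquad\text{for } x\in B_{5/8},\ r\le\tfrac1{8}.$$

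We conclude by Hedberg's argument \cite{H}. Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\nabla f|\chi_{B_{3/4}}$, so that $\|\mathcal M\|_{L^2}\le C$. By the Poincar\'e inequality on dyadic balls, at a Lebesgue point $x$ the value $f(x)$ differs from the average of $f$ on $B_r(x)$ by at most $Cr\mathcal M(x)$. So for a.e. $x\in B_{5/8}$ and all $r\le\frac18$,
$$f(x)\le Cr\mathcal M(x)+Cr^{(\alpha-1)/2}.$$
The choice $r=\frac18(1+\mathcal M(x))^{-2/(3-\alpha)}$ gives $f\le C(1+\mathcal M)^{1/p}$. Thus $|\nabla\bar u|^p\le C(1+\mathcal M)^2$, and $|\bar u|$ is bounded in $W^{1,p}(B_{5/8})$. We differentiate \eqref{abs} and apply the $W^{2,p}$ estimate.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{T2}$]
We apply Proposition \ref{P3}, after rescaling, in small balls which cover $B_{1/2}$. In any dimension the Evans--Krylov theorem provides some $\alpha>0$, which gives $p>3$. For $n=3$, Theorem \ref{T1} provides $\alpha>1/2$, which gives $p>5$.
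\end{proof}

\end{document}
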